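# Polynomial evaluation in (1+o(1))n space, and high-rate locally correctable codes with 2^{O(√log n)} queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a finite field of characteristic two and at most quasipolynomial size, a polynomial of degree less than $n$ can be stored in $(1+o(1))n$ field elements and evaluated anywhere with $2^{O(\sqrt{\log n})}$ probes. Earlier data structures with subpolynomially many probes use superlinear space. The same construction gives binary locally correctable codes of any constant rate below one with $2^{O(\sqrt{\log n})}$ queries. This improves the $2^{O(\sqrt{\log n\log\log n})}$ bound of Kopparty, Meir, Ron-Zewi and Saraf. It also polynomially reduces the redundancy of binary batch and PIR codes with near-linear availability.

## 1. Results and previous work

Logarithms are base 2. For $1\le\lambda\le\log n$, put
$$\mu(n,\lambda)=\sqrt{\log n}+(\log n)^{1/3}\lambda^{2/3}.$$
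Thus $\mu=O(\sqrt{\log n})$ whenever $\lambda\le(\log n)^{1/4}$. We count probes and queries, not computation time.

### Polynomial evaluation

The problem is to store $f\in\mathbb F_q[X]$ of degree less than $n\le q$ so that any value $f(x)$ can be found by reading few cells. A cell holds one field element, so $n$ cells are necessary.

- Kedlaya and Umans [KU] use $n^{1+\delta}\log^{1+o(1)}q$ bits and read $\mathrm{polylog}(n)\log^{1+o(1)}q$ bits, over every finite field.
- Bhargava, Ghosh, Kumar and Mohapatra [BGKM] give an algebraic structure with $n^{1+o(1)}$ cells and $n^{o(1)}$ probes, for fixed characteristic and quasipolynomial $q$.
- Linear space forces $\Omega(\log q)$ probes when $q\ge n^{1+\Omega(1)}$ [L]. In the Boolean version with $n$ data bits, redundancy $\rho$ and $t$ probes satisfy $(\rho+1)t=\Omega(n/\log n)$ [GM].

These bounds leave open whether linear space, or even space $(1+o(1))n$, permits $n^{o(1)}$ probes. We show that it does in characteristic two.

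**Theorem 1.** Let $q\ge n$ be a power of two and let $1\le\lambda\le\log n$. Polynomial evaluation has a deterministic, nonadaptive, $\mathbb F_q$-linear data structure with at most $(1+2^{-\lambda})n$ cells and $(\log q)^{O(1)}2^{O(\mu(n,\lambda))}$ probes.

The closest earlier result I know is also in [BGKM]. Over the fields treated there, the rank of an $n\times n$ Vandermonde matrix drops to $n/\exp(\Omega(\varepsilon^7\sqrt{\log n}))$ after $n^{O(\varepsilon)}$ changes per row. That theorem treats $n$ points at a time. Even if it were extended to a data structure and to subconstant $\varepsilon$, its parameters would give $2^{O((\log n)^{13/14})}$ probes.

### Locally correctable codes

A code is *locally correctable* from a $\delta$ fraction of errors with $Q$ queries if any codeword symbol can be recovered, with probability at least $2/3$, from $Q$ queries to any word that is $\delta$-close to the codeword.

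Rate near one with $n^\varepsilon$ queries was achieved in [KSY, GKS, HOW]. The best previous bound I know for binary codes, at any constant rate, is $2^{O(\sqrt{\log n\log\log n})}$ [KMRS]. This is also the best bound I know for the weaker notion of local decodability. Yankovitz [Y] obtains polylogarithmically many queries, but each query reads a symbol of up to $n^\varepsilon$ bits.

**Theorem 2.** For every $R<1$ there are $\delta>0$ and an infinite family of binary linear codes of rate at least $R$ that are locally correctable from a $\delta$ fraction of errors with $2^{O(\sqrt{\log n})}$ queries, where $n$ is the length.

Being linear, these codes are also locally decodable.

### Batch and PIR codes

A $B$-batch code can recover any list of $B$ information symbols, repetitions allowed, from pairwise disjoint sets of positions. A $B$-PIR code need only handle $B$ copies of one symbol.

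For $B=n^{1-\alpha}$ with small $\alpha$, the best binary constructions I know come from multiplicity and lifted multiplicity codes [AY, HPPVY]. They have redundancy $n^{1-\Theta(\alpha^2)}$.

**Theorem 3.** There is an absolute constant $c>0$ such that, for every $\alpha\in(0,1)$ and all large $n$, there is a binary linear $\lfloor n^{1-\alpha}\rfloor$-batch code of length $n$ and redundancy at most $n^{1-c\alpha^{3/2}}$.

### The idea

Hemenway, Ostrovsky and Wootters [HOW] compose a reconstruction procedure that tolerates no errors into a large tree. The tree is too large for a union bound to exclude errors. They instead use a large-deviation bound to limit the number of bad steps on every root-to-leaf path, and they design the decoder to tolerate that many.

Our argument resembles theirs, with dimension in place of probability. Our inner procedure evaluates a polynomial in a small block of variables, and it is correct only on a subspace of small codimension. We compose it over so many blocks that we cannot require every step to be correct. We therefore expand the composition as a tree, with a cheap branch and an expensive correction branch at each step. Paths with few corrections are affordable. Paths with many corrections all vanish on one subspace, whose codimension obeys a large-deviation bound.

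This lets us avoid reading a whole symbol of a multiplicity code, which is the source of the $\log\log n$ in [KMRS].

## 2. The main technical statement

The *loss* of a subspace $G\subseteq V$ is $1-\dim G/\dim V$. Two families of linear functionals on $V$ are *$t$-equivalent on $G$* if every member of either family agrees on $G$ with a linear combination of at most $t$ members of the other.

Let $h$ be a power of 4, let $d=2^h$, and let $\mathbb F$ be a field containing $\mathbb F_{d^3}$. Let $P(m,d)$ be the space of $m$-variate polynomials over $\mathbb F$ with all individual degrees less than $d$. Let $\mathcal E(m,d)$ be the family of evaluations at points of $\mathbb F_{d^3}^m$. This family spans $P(m,d)^*$.

**Theorem 4.** For all such $h$ and $\mathbb F$, and all $m,\lambda\ge1$, some basis of $P(m,d)^*$ is $t$-equivalent to $\mathcal E(m,d)$ on a subspace of loss at most $2^{-\lambda}$, where
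$$\log t=O(h+m+\lambda\sqrt m).$$

We prove this by repeatedly replacing $h$ with $h/4$. For $h\ge16$, set
$$\sigma=2^{h/4},\qquad r=\sigma^3,\qquad K=\sqrt\sigma .$$
Then $d=r\sigma$ and $d^3=r^4$.

An *$(\varepsilon,t)$-reduction* in $m$ variables at level $h$ is a linear isomorphism
$$P(m,d)\longrightarrow\bigoplus_{y\in\mathbb F_r^m}P(m,\sigma),\qquad f\longmapsto(F_y)_y,$$
together with a subspace of loss at most $\varepsilon$ on which $\mathcal E(m,d)$ is $t$-equivalent to the family
$$\{f\mapsto F_y(u):\ y,u\in\mathbb F_r^m\}.$$
Since $r=\sigma^3$, this family consists of one copy of $\mathcal E(m,\sigma)$ for each $y$. In particular, it spans the dual space.

## 3. The inner procedure

The next lemma adapts the line decoder of multiplicity codes [KSY] to individual degrees. Passing to a subfield along a line or curve is as in [BGKM].

**Lemma 5.** For $h\ge16$ and $1\le w\le K$, there is a $(2w/K,\,d^3)$-reduction in $w$ variables at level $h$.

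**Proof.** Put $\pi(T)=T-T^r$. The polynomials $\pi^bT^j$ with $0\le b<\sigma$ and $0\le j<r$ have the distinct degrees $0,\dots,d-1$. Hence each $f\in P(w,d)$ has a unique expansion
$$f=\sum_{b\in\{0,\dots,\sigma-1\}^w}f_b(X)\prod_i\pi(X_i)^{b_i},\qquad f_b\in P(w,r).$$
Write $|b|=\sum_i b_i$. For $\ell\ge0$, let $f^{[\ell]}$ be the sum of the terms with $\ell K\le|b|<(\ell+1)K$.

*The map.* Fix $y\in\mathbb F_r^w$. In $f^{[\ell]}(y+Z)$, keep only the monomials $Z^c$ satisfying
$$|c|<(\ell+1)K\quad\text{and}\quad c_i<\sigma\ \text{ for all }i.\tag{1}$$
Let $F_y(Z)$ be the sum over $\ell$ of these truncations.

We have $\pi(y_i+Z_i)=Z_i-Z_i^r$. So the term indexed by $b$ contributes only monomials $Z^c$ with $c\ge b$ coordinatewise.

Suppose $f\ne0$, and choose a coordinatewise minimal $b$ with $f_b\neq0$. The coefficient of $Z^b$ in $F_y$ is then $f_b(y)$. This is nonzero for some $y$, because $f_b$ has individual degrees less than $r$. The map is therefore injective. Both sides have dimension $d^w$, so it is an isomorphism.

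*The subspace.* Call $b$ *good* if every $b_i\le\sigma-K$ and $(|b|\bmod K)\le K-w$. Since $K$ divides $\sigma$, the residue of $|b|$ is uniform when $b$ is uniform. The fraction of indices that are not good is thus at most
$$wK/\sigma+w/K=2w/K.$$
Let $G$ consist of those $f$ for which $f_b=0$ unless $b$ is good. Its loss is at most $2w/K$.

Let $f\in G$. The second condition in (1) now follows from the first: we have $c\ge b$ and $|c|-|b|<K$, so $c_i<b_i+K\le\sigma$. Also, the term indexed by $b$ has total degree less than $r(|b|+w)$. Hence
$$\deg f^{[\ell]}<r(\ell+1)K.\tag{2}$$

*Restriction to a line.* Fix $x,u\in\mathbb F_r^w$, and put
$$g(T)=f(x+Tu),\qquad g_\ell(T)=f^{[\ell]}(x+Tu).$$
Since $\pi(x_i+Tu_i)=u_i\pi(T)$, the polynomial $g_\ell$ is divisible by $\pi^{\ell K}$. By (2), the quotient has degree less than $rK$. So $g=\sum_\ell g_\ell$ is the unique expansion of $g$ in base $\pi^K$, and $g$ determines every $g_\ell$.

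For $p\in\mathbb F_r$ and an indeterminate $S$, the definition of $F$ gives
$$F_{x+pu}(Su)=\sum_\ell\Big(g_\ell(p+S)\bmod S^{(\ell+1)K}\Big).\tag{3}$$
Thus $g$ determines the left side of (3) for every $p$.

Conversely, the $\ell$-th summand in (3) is divisible by $S^{\ell K}$, so the summands occupy disjoint ranges of degrees. The left sides of (3) therefore determine $g_\ell$ modulo $(T-p)^{(\ell+1)K}$ for every $p\in\mathbb F_r$. By (2) and the Chinese remainder theorem, they determine each $g_\ell$, and hence $g$.

We have $\deg g<wd\le r^2$, and the left side of (3) has degree less than $w\sigma\le r$. So, on $G$, the two lists
$$\big(f(x+\beta u)\big)_{\beta\in\mathbb F_{r^2}}\qquad\text{and}\qquad\big(F_{x+pu}(su)\big)_{p,s\in\mathbb F_r}$$
determine each other. Their entries are linear in $f$. Hence, on $G$, each entry of either list is a linear combination of the $r^2$ entries of the other.

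*Counting.* Every functional $F_y(u)$ occurs in a list of the second kind. It is therefore a combination of $r^2$ members of $\mathcal E(w,d)$.

Every point of $\mathbb F_{r^2}^w$ has the form $x+\beta u$ with $x,u\in\mathbb F_r^w$. Evaluation there is therefore a combination of $r^2$ functionals $F_y(u)$.

Finally, every point of $\mathbb F_{r^4}^w$ lies on a line $x'+Tu'$ with $x',u'\in\mathbb F_{r^2}^w$. Interpolation on that line uses $r^2$ points of $\mathbb F_{r^2}^w$. The total is at most $r^4=d^3$ functionals. ∎

## 4. Tolerating a few bad steps on each path

The next lemma resembles the path argument of [HOW]. Related expansions appear in non-rigidity proofs for Kronecker products [A, Ki].

**Lemma 6.** For $i=1,\dots,k$, let $V_i$ have dimension at most $N$, and let $G_i\subseteq V_i$ have loss at most $\eta$. Suppose that $\mathcal A_i$ and $\mathcal B_i$ each span $V_i^*$ and are $t$-equivalent on $G_i$.

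Then, for every integer $\nu\ge0$ and real $z\ge1$, the product families $\{a_1\otimes\dots\otimes a_k:a_i\in\mathcal A_i\}$ and $\{b_1\otimes\dots\otimes b_k:b_i\in\mathcal B_i\}$ are $(2t)^kN^\nu$-equivalent on a subspace of $\bigotimes_iV_i$ of loss at most
$$(1+z\eta)^kz^{-(\nu+1)}.$$

**Proof.** Choose complements $V_i=G_i\oplus H_i$. The tensor product is the direct sum of spaces $V_I$ for $I\subseteq[k]$, where $V_I$ has factor $H_i$ for $i\in I$ and factor $G_i$ otherwise. Let
$$G=\bigoplus_{|I|\le\nu}V_I.$$
Its loss equals $\Pr[Y\ge\nu+1]$, where $Y$ is a sum of independent Bernoulli variables with means $\dim H_i/\dim V_i\le\eta$. Markov's inequality applied to $z^Y$ gives the stated bound.

Given $a_i\in\mathcal A_i$, write $a_i=s_i+e_i$, where $s_i$ is a combination of at most $t$ members of $\mathcal B_i$ and $e_i$ vanishes on $G_i$. Since $\mathcal B_i$ spans, $e_i$ is a combination of at most $N$ of its members.

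Expand $\bigotimes_i(s_i+e_i)$ into $2^k$ terms, one for each path of choices. Consider a term with more than $\nu$ factors $e_i$. For any $I$ with $|I|\le\nu$, one of those factors has $i\notin I$, so the term vanishes on $V_I$. It therefore vanishes on $G$.

Every remaining term is a combination of at most $t^kN^\nu$ products of members of the $\mathcal B_i$. The reverse direction is symmetric and uses the same $G$. ∎

**Corollary 7.** Let $h\ge16$ and $\lambda'\ge1$, and let $w$ be an integer with $1\le w\le\min(m,2^{h/16-1})$. There is a $(2^{-\lambda'},t)$-reduction in $m$ variables at level $h$ with
$$\log t\le 8mh/w+32w\lambda'+128m2^{-h/32}.$$

**Proof.** Split the variables into $k=\lceil m/w\rceil\le2m/w$ blocks of size at most $w$. Take the tensor product of the isomorphisms from Lemma 5. Apply Lemma 6 with
$$N=d^w,\qquad \eta=2^{-h/16}\ge 2w/K,\qquad z=2^{h/32},\qquad \nu=\big\lfloor32(\lambda'+2k/z)/h\big\rfloor.$$
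Then $(1+z\eta)^k\le2^{2k/z}$ and $z^{\nu+1}\ge2^{\lambda'+2k/z}$, so the loss is at most $2^{-\lambda'}$. Moreover,
$$\log t\le k(3h+1)+\nu wh\le4kh+32w\lambda'+64kw/z.$$
Substituting $k\le 2m/w$ finishes the proof. ∎

## 5. Proof of Theorem 4

Call a basis and subspace as in Theorem 4, with loss at most $\varepsilon$, an *$(\varepsilon,t)$-solution* at level $h$. We use two facts.

1. Every level has a $(0,2^{mh})$-solution. Take any basis and the whole space. Both families span a space of dimension $2^{mh}$.
2. An $(\varepsilon,t)$-reduction at level $h$ and an $(\varepsilon',t')$-solution at level $h/4$ give an $(\varepsilon+\varepsilon',tt')$-solution at level $h$. Use the given basis on each component $F_y$. Intersect the subspace of the reduction with the subspace on which every $F_y$ lies in the subspace of the solution. Then substitute one sparse expression into the other.

So losses add, and so do the *costs* $\log t$.

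Let $h_0$ be the starting level. Let $H$ be the least power of 4 with $H\ge16(\lambda+\log m+3)$. We descend through the levels $h_0,h_0/4,\dots$ as follows.

**Levels $h>H$.** Here $m\le2^{h/16-1}$, so we apply Lemma 5 with $w=m$. The loss at level $h$ is at most $2^{-h/16}$. These losses sum to at most $2^{-H/16}\le2^{-\lambda-1}$. The costs $3h$ sum to at most $4h_0$.

**Levels $h=H/4^i$ with $i\ge0$, $h\ge16$ and $4^i\le m$.** Apply Corollary 7 with
$$w=\min\big(2^{h/16-1},\ \lceil\sqrt m/2^i\rceil\big),\qquad\lambda'=\lambda+i+2.$$
These losses sum to at most $2^{-\lambda-1}$. Furthermore,
$$mh/w\le2mh2^{-h/16}+2^{-i}H\sqrt m,\qquad w\lambda'\le2^{1-i}(\lambda+i+2)\sqrt m.$$
The sums of $h2^{-h/16}$ and of $2^{-h/32}$ over all levels are bounded by absolute constants. These levels therefore cost $O(m+H\sqrt m)$ in total.

**The first remaining level.** Here either $h\le4$, or $h=H/4^i$ with $4^i>m$. Fact 1 finishes the descent with no loss and cost $mh\le4m+H$.

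The total loss is at most $2^{-\lambda}$. Since $\sqrt m\log m=O(m)$, the total cost is
$$O(h_0+m+H\sqrt m)=O(h_0+m+\lambda\sqrt m).\qquad∎$$

Both applications use the following consequence. Write $\mu=\mu(n,\lambda)$, and note that $\lambda\le\mu$. If $h\ge\mu$ and $2^{mh}\le n$, then $m\le(\log n)/\mu$, so
$$m\le\sqrt{\log n}\le h,\qquad\lambda\sqrt m\le(\log n)^{1/3}\lambda^{2/3}\le h.\tag{4}$$
In this range, Theorem 4 applied with $\lambda+O(1)$ in place of $\lambda$ gives $t=2^{O(h)}$.

## 6. Proof of Theorem 1

Write $q=2^a$ and $\varepsilon=2^{-\lambda-3}$. Let $h$ be the least power of 4 with $h\ge\max(\mu,\log a)$, and let $d=2^h$. It suffices to achieve $2^{O(h)}$ probes.

Let $\mathbb F$ be the compositum of $\mathbb F_q$ and $\mathbb F_{d^3}$. Then
$$e:=[\mathbb F:\mathbb F_q]\le3h,\qquad[\mathbb F:\mathbb F_{d^3}]\le a\le d.$$
In Steps 1 and 2, a cell holds an element of $\mathbb F$.

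**Step 1: a large subspace.** We claim that for every $1\le n'\le n$ there is a subspace $U\subseteq\mathbb F[X]_{<n'}$ of codimension at most $2\varepsilon n'$ with the following property. Its members can be stored linearly in at most $n'$ cells and evaluated at any point of $\mathbb F$ with $2^{O(h)}$ probes.

If $\varepsilon n'<d$, store and read all the coefficients. Otherwise take the largest $m\ge1$ with $d^m\le\varepsilon n'$. Cut the coefficient list into $\lfloor n'/d^m\rfloor<d/\varepsilon$ pieces of length $d^m$. Require the leftover coefficients, of which there are at most $\varepsilon n'$, to be zero.

As in [KU], write each piece as $\tilde f(X,X^d,\dots,X^{d^{m-1}})$ for a unique $\tilde f\in P(m,d)$. Require each $\tilde f$ to lie in the subspace of loss at most $\varepsilon$ from Theorem 4. These requirements define $U$. Store the values of the $d^m$ basis functionals on each $\tilde f$. By (4), a value of $\tilde f$ on $\mathbb F_{d^3}^m$ costs $2^{O(h)}$ probes.

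Now let $v\in\mathbb F^m$. Write $\mathbb F=\mathbb F_{d^3}(\theta)$ and $v=\gamma(\theta)$, where $\gamma\in\mathbb F_{d^3}[T]^m$ has degree less than $a$. The polynomial $\tilde f(\gamma(T))$ has degree less than $amd\le d^3$. Its values on $\mathbb F_{d^3}$ therefore determine $\tilde f(v)$. Doing this for every piece proves the claim.

**Step 2: all polynomials.** We recurse on the missing dimensions, in the spirit of [DGW]. Let $U$ have codimension $c'$. Since $n'\le|\mathbb F|$, evaluations span $U^*$. So there is a set $I\subseteq\mathbb F$ of size $n'-c'$ such that restriction $U\to\mathbb F^I$ is bijective.

Given $f\in\mathbb F[X]_{<n'}$, let $g\in U$ agree with $f$ on $I$. Then
$$f=g+f'\prod_{\xi\in I}(X-\xi),\qquad\deg f'<c'\le2\varepsilon n'.$$
Both $g$ and $f'$ depend linearly on $f$. The product does not depend on $f$, so evaluating it needs no probes.

Store $g$ by Step 1 and store $f'$ recursively. There are $O(\log n)$ rounds. The total is at most $n'/(1-2\varepsilon)$ cells and $2^{O(h)}$ probes.

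**Step 3: returning to $\mathbb F_q$.** If $\varepsilon n<3h$, store and read all the coefficients. Otherwise write
$$f(X)=\sum_{j=0}^{e-1}X^jf_j(X^e).$$
Choose a basis $(\theta_j)$ of $\mathbb F$ over $\mathbb F_q$. Store $\sum_j\theta_jf_j$ by Step 2, with $n'=\lceil n/e\rceil$. For $x\in\mathbb F_q$, its value at $x^e$ reveals every $f_j(x^e)$, and hence $f(x)$.

Each cell over $\mathbb F$ occupies $e$ cells over $\mathbb F_q$. The number of probes remains $2^{O(h)}$, and the space is at most
$$\frac{n+3h}{1-2\varepsilon}\le\frac{1+\varepsilon}{1-2\varepsilon}\,n\le(1+8\varepsilon)n=(1+2^{-\lambda})n.\qquad∎$$

## 7. Proofs of Theorems 2 and 3

Call a code of length $n$ *$Q$-smooth* if each coordinate has a randomized nonadaptive reconstruction procedure that:

- is always correct on uncorrupted codewords;
- reads at most $Q$ positions;
- reads each fixed position with probability at most $Q/n$.

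**Proposition 8.** For all $1\le\lambda\le\log n$, there is a binary linear $2^{O(\mu(n,\lambda))}$-smooth code of length $n$ and redundancy at most $2^{-\lambda}n$.

Passing from a sparse-plus-low-rank decomposition to a high-rate code follows an idea of Dvir [D]. Discarding frequently queried positions follows [KT].

**Proof.** Let $\varepsilon=2^{-\lambda-2}$. Let $h$ be the least power of 4 with $h\ge\mu$, and put $d=2^h$ and $\mathbb F=\mathbb F_{d^3}$.

If $\varepsilon n<3hd$, then $n=2^{O(\mu)}$, and the $n$-smooth code $\mathbb F_2^n$ suffices. Otherwise take the largest $m\ge1$ with $n_0:=3hd^m\le\varepsilon n$, and put $N=d^m$.

Theorem 4 and (4) give a basis $\varphi_1,\dots,\varphi_N$ and a subspace $G$ of loss at most $\varepsilon$, with $t=2^{O(h)}$. For each $v\in\mathbb F^m$, fix an expression for $f(v)$ on $G$ that uses a set $J(v)$ of at most $t$ basis indices.

Call $j$ *heavy* if $\Pr_v[j\in J(v)]>t/(\varepsilon N)$ for uniform $v$. These probabilities sum to at most $t$, so at most $\varepsilon N$ indices are heavy. Hence the code
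$$C_0=\big\{(\varphi_j(f))_{j\le N}:\ f\in G,\ \ \varphi_j(f)=0\text{ for every heavy }j\big\}$$
has rate at least $1-2\varepsilon$. Reconstruct a coordinate $\varphi_i(f)$ in three stages.

1. Express it through at most $t$ values $f(v)$.
2. Choose a uniform $u\in\mathbb F^m$. Interpolate each $f(v)$ from the values $f(v+su)$ at $md$ fixed distinct nonzero scalars $s$. This is possible because $\deg f<md<d^3$.
3. Obtain each $f(v+su)$ by reading the non-heavy positions in $J(v+su)$. The heavy positions are known to be zero.

This reads at most $t^2md$ positions. Each point $v+su$ is uniform, so a fixed position is read with probability at most $t^2md/(\varepsilon N)$. Thus $C_0$ is $2^{O(h)}$-smooth.

Write each symbol as $3h$ bits in a fixed basis over $\mathbb F_2$. This gives a binary linear $2^{O(h)}$-smooth code of length $n_0$ and the same rate. Take the direct sum of $\lfloor n/n_0\rfloor$ copies and pad with zeros to length $n$.

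The redundancy is at most $2\varepsilon n+n_0\le2^{-\lambda}n$. The smoothness parameter grows by a factor of at most $n/n_0<d/\varepsilon=2^{O(h)}$. Since $h<4\mu$, the proposition follows. ∎

We now use Alon–Edmonds–Luby distance amplification in the following published form.

**Lemma 9** ([KMRS], Lemma 3.2 of arXiv:1504.05653). Let $W$ be an $\mathbb F_2$-linear code over an alphabet $\Lambda$, of rate $R_W$, that is locally correctable from a $\tau_W$ fraction of errors with $Q$ queries. For all $0<\tau<1/2$ and $0<\varepsilon<1$, there is an $\mathbb F_2$-linear code $C$ such that:

- $|C|=|W|$, and $C$ has rate at least $R_W(1-2\tau-\varepsilon)$;
- its alphabet is $\Lambda^p$, with $p=\mathrm{poly}(1/(\varepsilon\tau_W))$;
- it is locally correctable from a $\tau$ fraction of errors with $Q\cdot\mathrm{poly}(1/(\varepsilon\tau_W))$ queries.

**Proof of Theorem 2.** Fix $\varepsilon\in(0,1/4)$ with $(1-\varepsilon)^2(1-3\varepsilon)\ge R$. Proposition 8 with $\lambda=\log(1/\varepsilon)$ gives a $Q$-smooth binary code of length $n$ and rate at least $1-\varepsilon$, with $Q=2^{O(\sqrt{\log n})}$. By a union bound over the corrupted positions, it is locally correctable from a $1/(3Q)$ fraction of errors.

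Apply Lemma 9 with $\tau=\varepsilon$. The resulting code has symbols of $p=\mathrm{poly}(Q)$ bits, and its corrector makes $\mathrm{poly}(Q)$ queries.

Encode each symbol with a binary linear code of dimension $p$, rate at least $1-\varepsilon$ and relative distance at least some $\delta_0(\varepsilon)>0$. Such codes exist by the Gilbert–Varshamov bound, with the identity code serving for bounded $p$. Simulate each query by reading the corresponding block and decoding to a nearest inner codeword.

If at most an $\varepsilon\delta_0/3$ fraction of the bits is corrupted, then less than an $\varepsilon$ fraction of the blocks decodes incorrectly. The simulated corrector therefore succeeds with probability at least $2/3$. The final code has rate at least $R$ and length $\Theta(n)$. Its query complexity is $\mathrm{poly}(Q)=2^{O(\sqrt{\log n})}$. ∎

**Proof of Theorem 3.** Apply Proposition 8 with $\lambda=c\alpha^{3/2}\log n$. The redundancy is as claimed, and
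$$\mu=\sqrt{\log n}+c^{2/3}\alpha\log n.$$
For a small absolute constant $c$ and all large $n$, the code is $Q$-smooth with $Q\le n^{\alpha/2}$.

Encode systematically and choose recovery sets greedily, following the connection between smooth and batch codes in [IKOS]. Before any request is served, fewer than $n^{1-\alpha}Q$ positions have been used. A random recovery set for that request meets them with probability less than $n^{-\alpha}Q^2\le1$. So a disjoint recovery set exists. ∎

## 8. What remains open

Theorem 1 does not cover fields of large characteristic. The bound $2^{O(\sqrt{\log n})}$ is not known to be optimal in Theorem 1 or Theorem 2, where the known lower bounds are roughly logarithmic. In Theorem 3, the Singleton bound leaves room to replace $\alpha^{3/2}$ by $\alpha$.
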